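\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bA}{\mathbf A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\sw}{\mathsf w}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\runin}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title[Monolayers on the Ising interface]{Condensation of monolayers on the interface of the three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 82B20, 82B24. Secondary: 60F10}
\keywords{Ising model, interface, condensation, step free energy}

\begin{abstract}
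We fix the magnetization of the low temperature three-dimensional Ising model, in a box of size $N$ with Dobrushin boundary conditions, at $\delta N^2$. We prove that, as $\delta$ grows, the interface acquires macroscopic monolayers one at a time, through an infinite sequence of first order transitions. Their boundaries converge to Wulff shapes and Wulff plaquettes. This picture was conjectured by Ioffe and Shlosman, who proved it for a solid-on-solid simplification of the model.
\end{abstract}
\maketitle

\section{Introduction: condensation on a flat interface}

A low temperature Ising phase absorbs a moderate excess of opposite spins by Gaussian fluctuations. Beyond a threshold the excess condenses into one large droplet \cite{DS,BCK}. In a three-dimensional box of size $N$ the threshold is of order $N^{9/4}$. If the box already contains a flat interface, condensation should start earlier. An excess of order $N^2$ costs the bulk a free energy of order $N$, and so does a monolayer of diameter $N$ laid on the interface. Bodineau, Schonmann and Shlosman \cite{BSS} argued that the facets of the Ising crystal grow by the sudden creation of such monolayers.

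Ioffe and Shlosman \cite[Section 2]{IS1} conjectured a precise picture for the Ising model with Dobrushin boundary conditions. They proved it for the first two monolayers in a simplified model, in which a solid-on-solid (SOS) surface separates two Bernoulli fields. In \cite{IS2} they treated any fixed number of monolayers in the same simplified model; see also \cite[Section 2.2]{FS}. Related limit shapes are known for SOS and discrete Gaussian surfaces above a wall \cite{CLMST,CL}. For the Ising interface itself there are results on rigidity and local fluctuations \cite{D,GL}, on a single step \cite{M}, and on tilted interfaces \cite{LL}. The Wulff construction \cite{B,CP} works on a scale at which a monolayer is invisible. To our knowledge, not even the creation of the first monolayer has been proved for the Ising model.

In this paper we prove the conjectured picture for the Ising model, for every number of monolayers, at all temperatures below an absolute constant (Theorem \ref{main}). We keep the scheme of \cite{IS1}, which combines bulk limit theorems with large deviations of the interface through Bayes' rule. The difficulty is that an Ising step is a surface with overhangs, not a path, and it interacts through the bulk with other steps and with the boundary. Three arguments deal with this.
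\begin{itemize}
\item The four functions theorem reduces any number of layers to one. That correlation inequalities prevent steps from attracting each other is an idea of \cite{BEF}; for SOS contours see \cite{CMT}.
\item A superharmonic function shows that one step is not pinned by the boundary. For paths, such a result is due to \cite{IST}.
\item Comparison with a locally heated Ising model turns $L^1$ estimates into geometric ones.
\end{itemize}
We also borrow the polymer representation of decorated walls \cite{HKZ,M}, the device for making decoration weights positive \cite{DKS,IST}, the renewal decomposition of Ornstein--Zernike theory \cite{CIV}, and the covering argument of \cite{B,CP}.

\section{Informal description of the result}

We put the $(+)$-phase below the interface and fix the magnetization at $\delta N^2$. There are thresholds $0<\delta_1<\delta_2<\dots$, tending to infinity, with the following properties.

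\smallskip\noindent\textbf{0.} For $0\le\delta<\delta_1$ the interface is flat, apart from defects of size at most $\log N$.

\smallskip\noindent\textbf{I.} For $\delta_1<\delta<\delta_2$ there is one monolayer, which is macroscopic from birth. It has the Wulff shape of the step tension as long as this shape fits into the box. Afterwards it is a Wulff plaquette, that is, a square whose corners are rounded by quarters of a Wulff shape.

\smallskip\noindent\textbf{II, III, \dots} For $\delta_\ell<\delta<\delta_{\ell+1}$ there are $\ell$ monolayers. The lower $\ell-1$ are equal plaquettes. The top one is the same plaquette, or a Wulff shape of the same radius. At each threshold the total area jumps up, while the old layers shrink.

\section{The model}

Spins sit in the closed unit cubes with vertices in $\mathbb Z^3$. The cubes between heights $k-1$ and $k$ form \emph{layer} $k$. The configuration $\xi^j$ is $+$ exactly in the layers $k\le j$. A face of a cube is a \emph{plaquette}; it is \emph{broken} if it separates opposite spins. Two cells \emph{touch} if they intersect, and connectedness refers to this relation. Distances are taken in the supremum norm, and projections are vertical. Let
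\[
Q=[-1,1]^2,\qquad \Lambda=NQ,\qquad B=\Lambda\times[-H,H],\qquad H/N\to\varrho\in(0,\infty),
\]
with $H$ an integer. The measure $\PP_B$ is the Ising measure in $B$ with boundary condition $\xi^0$: each broken plaquette has weight $q=e^{-2\beta}$. Its limit as $H\to\infty$, with $N$ fixed, is $\PP$. With boundary condition $\xi^j$ we get $\PP^j$, a vertical shift of $\PP$. Let $M$ be the sum of the spins in $B$, and let $M_N$ be even integers with $M_N/N^2\to\delta\ge0$. We study $\PP_B(\,\cdot\mid M=M_N)$. The spontaneous magnetization is $m^*$, and $\chi=\sum_y\operatorname{Cov}^+(\sigma_0,\sigma_y)>0$ is the susceptibility.

The unbounded component of the broken plaquettes is the \emph{interface} $\Gamma$. The other components are \emph{contours}. We write $|\Gamma|$ for the number of plaquettes of $\Gamma$ over $\Lambda$, and $V(\Gamma)$ for the union of cubes which has boundary $\Gamma$ and lies below it. For a unit square $x$, the height $h_\Gamma(x)$ is the number of cubes over $x$ in $V(\Gamma)$ above height zero, minus the number outside $V(\Gamma)$ below height zero. The jump of $h_\Gamma$ across an edge is at most the number of plaquettes of $\Gamma$ over that edge. A \emph{level line} of layer $k$ is the projection of a component of the vertical plaquettes of $\Gamma$ in this layer.

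A horizontal plaquette of $\Gamma$ is a \emph{ceiling} plaquette if no other one has the same projection. The components of the remaining plaquettes are \emph{walls}. The \emph{size} of a wall is its number of plaquettes minus the number of squares it covers. We use Dobrushin's lemma \cite{D}; see also \cite[Section 2]{GL}. Distinct walls have disjoint projections. Each wall is a vertical translate of the only wall of a unique interface, whose height function we call the height of the wall. This gives a bijection between interfaces and families of such standard walls with disjoint projections, and $h_\Gamma$ is the sum of the heights of the walls.

The letter $K$ denotes absolute constants, and $\beta$ is so large that $Kq$ is small for each of them. The constants $c,C,C',\dots$ may depend on $\beta,\varrho,\delta$. All of these may change from line to line, and $N$ is large.

\section{Limit theorems in the bulk}\label{s:bulk}

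Fix $\Gamma$. Let $\mathcal R$ be the event that every contour has at most $N^{3/2}$ plaquettes. By the Peierls bound, $\PP_B(\mathcal R^c\mid\Gamma)\le e^{-N^{3/2}}$. For $|t|\le N^{-4/5}$ put
\[
L_\Gamma(t)=\log\EE_B(e^{tM}\mid\Gamma,\mathcal R).
\]
Let $\langle\cdot\rangle_{\Gamma,t}$ be the corresponding tilted measure, and $\langle\cdot\rangle^\pm_t$ its analogues with pure boundary conditions.

On $\mathcal R$ a contour $\gamma$ encloses at most $|\gamma|N^{3/4}$ cubes. The field therefore changes its weight by a factor at most $2^{|\gamma|}$, and the low temperature expansion converges uniformly. We use its standard consequences \cite[Chapters 5 and 7]{FV}, \cite{DS}. Covariances at distance $r$ are at most $Ke^{-r}$. One- and two-point functions change by at most $Ke^{-r}$ if $\Gamma$ or $\partial B$ is altered at distance more than $r$ and the spins stay in the same phase. Far from $\Gamma\cup\partial B$ they converge, as $N\to\infty$, to those of the pure phases. Hence, uniformly in $t$,
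\begin{gather}
L''_\Gamma\le K|B|,\qquad L''_\Gamma=(\chi+o(1))|B|\quad\text{if }|\Gamma|\le N^{5/2},\label{var}\\
\Delta(\Gamma,\Gamma'):=\sup_t|L'_\Gamma-L'_{\Gamma'}|\le K\big(|V(\Gamma)\triangle V(\Gamma')|+|\Gamma\triangle\Gamma'|\big).\label{Delta}
\end{gather}
For a cube $y$ put $r_y=\langle\sigma_y\rangle_{\Gamma,t}-\langle\sigma_y\rangle^\pm_t$, with the sign $+$ if $y\subset V(\Gamma)$ and $-$ otherwise. Then $|r_y|\le Ke^{-\dist(y,\Gamma)}$. If $\Gamma\subset\{|z|\le3H/4\}$, then
\begin{equation}\label{col}
T_x(\Gamma):=\sum_{y\text{ over }x}\langle\sigma_y\rangle_{\Gamma,t}=a_x+b_xh_\Gamma(x)+\sum_{y\text{ over }x}r_y+O(e^{-cN}),
\end{equation}
where $a_x,b_x$ do not depend on $\Gamma$ and $|b_x|\le2$. For $t=0$ we have $a_x=0$ by symmetry, and $|b_x-2m^*|\le Ke^{-\dist(x,\partial\Lambda)}$.

\begin{lem}\label{LLT}
Put $P_\Gamma=\PP_B(M=M_N\mid\Gamma)$ and fix $C$. If $|L'_\Gamma(0)-M_N|>CN^2$, then $P_\Gamma\le2e^{-(C-K\varrho)N}$. Otherwise, uniformly over $|\Gamma|\le N^{5/2}$,
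\begin{equation}\label{gauss}
P_\Gamma=\exp\Big\{-\frac{(M_N-L'_\Gamma(0))^2}{2\chi|B|}+o(N)\Big\}.
\end{equation}
If in addition $|\Gamma'|\le N^{5/2}$ and $\Delta(\Gamma,\Gamma')\le CN^2$, then
\begin{equation}\label{ratio}
P_\Gamma\le C'N^{3/2}e^{C'\Delta(\Gamma,\Gamma')/N}P_{\Gamma'} .
\end{equation}
\end{lem}

\begin{proof}
The first bound is Chebyshev's inequality with $t=\pm1/N$. In the other case \eqref{var} gives $t=O(1/N)$ with $L'_\Gamma(t)=M_N$. We claim that the tilted probability of $\{M=M_N\}$ is at least $cN^{-3/2}$.

Call a cube of a fixed sublattice of spacing $3$ free if it is at distance at least $2$ from $\Gamma\cup\partial B$ and its $26$ neighbours have equal spins. Given all the other spins, the free spins are independent and have means bounded away from $\pm1$. With probability at least $1/2$ there are $cN^3$ free spins, by the Peierls bound, and the conditional mean of $M$ is within $C'N^{3/2}$ of $M_N$, by \eqref{var}. The local limit theorem for Bernoulli sums gives the claim.

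Thus $P_\Gamma e^{L^*_\Gamma}\in[cN^{-3/2},2]$, where $L^*_\Gamma=\sup_t(tM_N-L_\Gamma(t))$. Now \eqref{var} gives \eqref{gauss}. If $t'=O(1/N)$ is optimal for $\Gamma'$, then $L^*_\Gamma\ge L^*_{\Gamma'}-|t'|\Delta(\Gamma,\Gamma')$, which gives \eqref{ratio}.
\end{proof}

\section{Weights of interfaces}

We apply the cluster expansion twice, in the following form \cite{KP}. Consider a hard-core gas in which an object of size $s$ has weight at most $(Kq)^s$ and at most $Ks$ vertices, and at most $K^s$ such objects contain a given vertex. Then the logarithm of the partition function is a sum over clusters. The clusters of total size at least $s$ through a vertex have total absolute weight at most $\frac12(K'q)^s$.

\runin{Polymers.} Summation over the contours gives $\Gamma$ the weight
\begin{equation}\label{w}
w(\Gamma)=q^{|\Gamma|}\exp\Big\{-\sum_{Y\text{ touches }\Gamma}\Phi(Y)\Big\}.
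\end{equation}
Here $Y$ runs over finite connected sets of at least six plaquettes, and $|\Phi(Y)|\le\psi(Y)/2$ with $\psi(Y)=(K_0q)^{|Y|}$. The function $\Phi$ vanishes unless $Y$ lies in the domain, and otherwise does not depend on the domain. In particular, $|\Gamma|>N^{5/2}/2$ has probability at most $e^{-N^2}$ under $\PP_B$ and $\PP$.

Consider the cylinder measure $\PP$. Let $n(Y,\Gamma)$ be the number of plaquettes of $\Gamma$ touching $Y$, and put $\Psi=n\psi-\Phi$. The sum of $n\psi$ over all $Y$ whose projection meets $\Lambda$ is $\kappa|\Gamma|+\mathrm{const}$, with $\kappa=O(q^6)$. Therefore
\[
w(\Gamma)\propto(qe^{-\kappa})^{|\Gamma|}\sum_{\mathcal Y}\prod_{Y\in\mathcal Y}\big(e^{\Psi(Y,\Gamma)}-1\big),
\]
where $\mathcal Y$ runs over finite sets of such $Y$ touching $\Gamma$. All terms are positive. We call the members of $\mathcal Y$ \emph{decorations}. Given $\Gamma$, they are independent, and $Y$ is present with probability at most $(Kq)^{|Y|}$. We always sample them from this conditional law, independently of the spins, also under $\PP_B$. Let $\mathcal D$ be the event that they all have $|Y|\le\log N$. Its conditional probability tends to one, uniformly over $|\Gamma|\le N^{5/2}$.

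The \emph{atoms} of $(\Gamma,\mathcal Y)$ are the following:
\begin{itemize}
\item each vertical plaquette, with size $1$;
\item the set of horizontal plaquettes over a multiply covered square, with size equal to their number minus one (so at least $2$);
\item each decoration, with size $|Y|$.
\end{itemize}
The \emph{support} is the graph formed by the edges of $\mathbb Z^2$ lying in the projections of the atoms. A \emph{polymer} $A$ is a decorated interface with nonempty connected support. Its size $\|A\|\ge4$ is the total size of its atoms.

Walls whose projections avoid a connected support have constant height on the squares touching that support, so they do not affect its decorations. By Dobrushin's lemma, $(\Gamma,\mathcal Y)$ is thus a hard-core gas of polymers with disjoint supports, and $h_\Gamma=\sum_Ah_A$. The activity $z(A)\le(Kq)^{\|A\|}$ is invariant under reflection in the horizontal plane. It is independent of $\Lambda$ if the support lies in the interior of $\Lambda$. For $u_A\ge0$ we have the Peierls bound
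\begin{equation}\label{peierls}
\EE\prod_{A\text{ present}}(1+u_A)\le\exp\sum_Az(A)u_A .
\end{equation}

Call $A$ \emph{large} if $\|A\|>\log N$, and \emph{small} otherwise. Let $\bA$ be the family of large polymers, $\|\bA\|$ their total size and $\bar h$ their total height. The \emph{profile} is $g_N(x)=\bar h(Nx)$. The bound \eqref{peierls} also holds for the small polymers given $\bA$. At most $K\log^2N$ small polymers can affect a given square, so they displace the interface by at most $K\log^3N$. From \eqref{peierls} and the Sobolev inequality,
\begin{equation}\label{tight}
\PP(\bA=\emptyset)\to1,\qquad\EE e^{\|\bA\|}\le2,\qquad\|\bar h\|_2\le\sum|\nabla\bar h|\le\|\bA\| .
\end{equation}
Hence $\|\bA\|\le CN$ confines $g_N$ to a compact set of integer valued $BV$ functions in $L^1(Q)$. We write $\cN(g,\eta)=\{\|g_N-g\|_1\le\eta\}$.

\runin{Dressed polymers.} Let $\bA$ now be a given compatible family of large polymers, with support $D$. By the second expansion, all its members are present with probability
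\[
\rho(\bA)=\prod_{A\in\bA}z(A)\,\exp\Big\{-\sum_{X\text{ meets }D}\phi(X)\Big\}.
\]
Here $X$ runs over finite connected sets of edges, with size $\|X\|=\max(4,\lceil|X|/4\rceil)$, and $|\phi(X)|\le\psi'(X)/2$ with $\psi'(X)=(K_1q)^{\|X\|}$. By the Peierls bound, the probability that $\bA$ is the whole large family lies in $[\rho(\bA)/2,\rho(\bA)]$. Put $\Psi'(X,D)=|X\cap D|\psi'(X)-\phi(X)$, where $|X\cap D|$, and $|D|$ below, count vertices. As before,
\begin{equation}\label{dress}
\rho(\bA)=\sum_{\mathcal X}\sw(\bA,\mathcal X),\qquad
\sw(\bA,\mathcal X)=e^{-\kappa'|D|}\prod_{A\in\bA}z(A)\prod_{X\in\mathcal X}\big(e^{\Psi'(X,D)}-1\big),
\end{equation}
where $\kappa'=O(q^4)$ and $\mathcal X$ runs over finite sets of $X$ meeting $D$. We regard the $X$ as further atoms of the \emph{dressed family} $\omega=(\bA,\mathcal X)$. An atom of size $s$ contributes a factor at most $(Kq)^s$ to $\sw$.

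The \emph{load} of an edge is the number of vertical plaquettes over it, plus $1/4$ for every other atom whose projection contains it. The sum of all loads is at most the total size.

\runin{Counting.} Each object that we count is specified in four steps:
\begin{enumerate}
\item its support $D$;
\item its walls, or pieces of walls, as connected sets of plaquettes modulo vertical shifts, rooted at vertices of $D$;
\item its $Y$, rooted at plaquettes of the interface whose projection touches $D$;
\item its $X$, rooted at vertices of $D$.
\end{enumerate}
Suppose the total size is $s$ and one vertex in each component of $D$ is given. Each step then chooses connected sets of total cardinality at most $Ks$, with at most $Ks$ possible roots. So there are at most $K^s$ objects.

\runin{Heating a region.} Let $U$ be a union of closed unit squares. In the \emph{heated} measure $\hat\PP$, plaquettes over $U$ have weight $2q$ instead of $q$. This is again a ferromagnet, with the same vertical symmetries. Choose $K_0$ so that also $|\hat\Phi|\le\psi/2$, and represent $\hat\PP$ by means of
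\[
\hat\Psi=n\psi+\hat n\,4^{|Y|}\psi-\hat\Phi ,
\]
where $\hat n$ counts the plaquettes of $\Gamma$ over $U$ that touch $Y$. The weight of such a plaquette acquires a further constant factor $1-O(q^6)$. The set of polymers is unchanged. The bounds \eqref{peierls}, \eqref{tight}, and the formula and bounds for $\rho$, hold for $\hat\PP$ too.

Let $s^+$ and $s^\partial$ be the total sizes of the atoms of $\bA$ within distance $N^{1/4}$ of $U$ and of $\partial U$, respectively. If $\|\bA\|\le CN$, then
\begin{equation}\label{heat}
\tfrac14s^+-Ks^\partial-1\le\log\frac{\hat\rho(\bA)}{\rho(\bA)}\le Ks^++1 .
\end{equation}
Indeed, heating does not change the factor of an atom whose projection misses $U$. It changes the factor of any atom of size $s$ by at most $K^{\pm s}$, and multiplies it by at least $(3/2)^s$ if the atom is deep inside $U$. Also $\hat\phi(X)=\phi(X)$ unless $X$ meets $U$. So the sum over $X$ changes by at most $\sum_{v\in D}Kq\,e^{-\dist(v,U)}\le Kqs^++1$.

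\section{Estimates in the polymer ensemble}

\runin{The top and the bottom of the box.} A plaquette is \emph{far} if it meets $\{|z|\ge H/4\}$. Let $n_f$ be the number of far plaquettes of $\Gamma$. We call $\Gamma$ \emph{low} if it lies in $\{|z|\le H/2\}$.

\begin{lem}\label{box}
If $\Gamma\subset\{|z|\le3H/4\}$, then $\frac13\le\PP_B(\Gamma)/\PP(\Gamma)\le2$. For every $C$ and large $N$, $\PP_B(n_f\ge CN)\le5e^{-q^2CN}$.
\end{lem}

\begin{proof}
Put $n^*=\min(n_f,12N^{7/4})$. We first show that
\begin{equation}\label{nstar}
\EE e^{2q^2n^*}\le2 .
\end{equation}
Condition on $\bA$ and let $s=\|\bA\|$. If $s\ge N^{7/4}$, then $2q^2n^*\le s$. Otherwise the set $Z$ of squares with $|\bar h|\ge H/8$ has $|Z|\le64s^2/H^2\le s$. A far plaquette belongs to a large polymer, or is a ceiling plaquette over $Z$, or belongs to a small polymer touching $Z$. By \eqref{peierls} the conditional expectation is at most $e^{Kq^2s}$. So \eqref{nstar} follows from \eqref{tight}.

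Now replace the cylinder by $B$ or by $B^+=\Lambda\times[-H,\infty)$. This multiplies \eqref{w} by at most $e^{q^2n+o(1)}$, where $n$ counts the far plaquettes on the truncated sides. The factor is $1+o(1)$ if $\Gamma\subset\{|z|\le3H/4\}$. Since $\PP(n_f=0)\to1$, in both domains $\Gamma$ has probability at most $2e^{q^2n}\PP(\Gamma)$.

Let $\cF^+$ be the increasing event that the unbounded cluster of $+$ cubes has at least $N^{7/4}$ cubes meeting $\{z\ge H/4\}$. Let $\cF^-$ be its mirror image with opposite spins, which is decreasing. The cluster lies in $V(\Gamma)$ and contains a cube adjacent to each plaquette of $\Gamma$. So on $\cF^\pm$ we have $n^*\ge N^{7/6}$, by isoperimetry, and off $\cF^\pm$ the corresponding side has at most $6N^{7/4}$ far plaquettes.

By monotonicity and \eqref{nstar}, $\PP_{B^+}(\cF^-)\le\PP(\cF^-)\le1/2$. By monotonicity and the FKG inequality,
\[
\PP_B(\cF^+)\le\PP_{B^+}(\cF^+)\le2\PP_{B^+}(\cF^+\setminus\cF^-)\le4\EE\big(e^{q^2n^*};n^*\ge N^{7/6}\big)\le8e^{-q^2N^{7/6}} .
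\]
The same holds for $\cF^-$. Off both events $n_f=n^*$. Hence \eqref{nstar} gives the tail bound. It also shows that the sum of the weights \eqref{w} in $B$ is at most $2+o(1)$ times that in the cylinder, which completes the first claim.
\end{proof}

\runin{The mean magnetization.} A decorated interface is \emph{$C$-tame} if it is low and
\begin{enumerate}
\item $\|\bA\|\le CN$;
\item the polymers meeting any lattice square $R$ have total size at most $|R|+CN$;
\item $|L'_\Gamma(0)-2m^*N^2\int g_N|\le N^{1.9}$.
\end{enumerate}

\begin{lem}\label{tame}
$\PP(\text{low but not $C$-tame})\le e^{-CN/2}$ for large $N$.
\end{lem}

\begin{proof}
Conditions (1) and (2) follow from \eqref{peierls} and Chebyshev's inequality. For (3), take $t=0$ in \eqref{col} and put $\lambda=\log^2N$. Call a square $x$ quiet if its distance from $\partial\Lambda$ and from the support of $\bA$ exceeds $3\lambda$. For such $x$, let $\Gamma_x$ be the interface built from the small polymers within distance $2\lambda$ of $x$. Over the $\lambda$-neighbourhood of $x$, the interface $\Gamma$ is $\Gamma_x$ raised by $\bar h(x)$. Hence
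\[
T_x(\Gamma)=2m^*\bar h(x)+T_x(\Gamma_x)+O(N^{-3}).
\]

Condition on $\bA$, and on each small polymer up to reflection. The reflections are then independent fair coins. The variable $T_x(\Gamma_x)$ is bounded by a power of $\log N$ and changes sign when all coins are reversed. Variables at mutual distances above $5\lambda$ are independent. Apply Hoeffding's inequality on each of $O(\lambda^2)$ sublattices. It shows that the sum over quiet squares is at most $N^{1.8}$ in absolute value, except with probability $e^{-N^{3/2}}$.

Under (1) there are at most $N\log^KN$ other squares. By \eqref{col}, \eqref{tight} and the Cauchy--Schwarz inequality, they contribute at most $N^{3/2}\log^KN$ to the difference in (3).
\end{proof}

\runin{Reading the profile from the spins.} Let $g\in L^1(Q)$ be integer valued, and cut $Q$ into $4^n$ equal square cells. Let $\cS_n(g,\theta)$ be the following event. For every cell and every layer $|k|\le n$, the spin over $Nx$ differs from that of $\xi^{g(x)}$ for at most a fraction $\theta$ of the points $x$ of the cell.

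\begin{lem}\label{dict}
Fix $g$, $C$ and $\eta>0$. For every large $n$ there is $\eta'>0$ such that, off an event of probability $3e^{-CN}$,
\[
\cN(g,\eta')\subset\cS_n(g,1/8),\qquad\cS_n(g,1/4)\subset\cN(g,\eta).
\]
This holds uniformly over heated measures.
\end{lem}

\begin{proof}
Assume $\|\bA\|\le CN$. A spin over $x$ can differ from that of $\xi^{\bar h(x)}$ for three reasons only.

First, $x$ may be covered by a large polymer. This concerns at most $CN$ squares. Second, $x$ may lie in the bounding rectangle of a small polymer, whose area is at most $\|A\|^2\le\|A\|\log N$. Use \eqref{peierls} with $1+u_A=e^{\|A\|^2/\log N}$ for the small polymers whose rectangle meets a given cell. It shows that this concerns less than $1/30$ of the cell, except with probability $e^{-cN^2/\log N}$. Third, the cube may be enclosed by a contour. A contour $\gamma$ encloses at most $|\gamma|$ cubes of a layer, so the same argument applies to contours.

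Thus $\cS_n(g_N,1/10)$ holds with the required probability, and the first inclusion follows. On $\cS_n(g,1/4)$ the sets $\{g_N\ge k\}$ and $\{g\ge k\}$, $|k|\le n$, then differ on at most $2/5$ of each cell, and so of each coarser cell. By Lebesgue's density theorem, only $g$ has this property for all $n$. Compactness gives the second inclusion.
\end{proof}

\section{The step tension}

A \emph{strip} is a set $\{j<x_1<j+1\}$, and a \emph{row} is a set $\{j<x_2<j+1\}$. Their loads are the sums of the loads of the edges that cross them. If the height is not constant along a strip, its load is at least $1$. If this load is less than $5/4$, then only one edge of the strip is loaded, and it carries one vertical plaquette and nothing else. Such an edge is a \emph{cut}.

A \emph{bridge} with displacement $(n,m)$, $n\ge1$, is an interface in the whole space, together with atoms $Y$ and $X$, with the following properties.
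\begin{itemize}
\item Over $\{x_1<1\}$ it is an undecorated straight step along $x_2=0$, of height $0$ to the south and $1$ to the north. Over $\{x_1>n\}$ it is such a step along $x_2=m$.
\item The support $D$ of its walls and its $Y$ is connected, and every $X$ meets $D$.
\end{itemize}
Its size $\|\pi\|$ and weight $\sw(\pi)$ are computed as in \eqref{dress}, with the weights of the whole plane. We count the atoms and vertices over $\{1\le x_1\le n\}$, together with the cut in the strip $j=n$. An undecorated path of $k$ edges has weight $p^k$, where $p=qe^{-\kappa-\kappa'}\in[q/2,q]$.

Atoms on opposite sides of a cut do not interact, so weights multiply under concatenation. The total weight $G(n,m)$ of bridges is therefore supermultiplicative, and $p^{n+|m|}\le G(n,m)\le(Kq)^{n+|m|}$. Hence
\[
\tau^\circ(v)=-\lim_{k\to\infty}k^{-1}\log G(kv)
\]
extends to a convex homogeneous function on $\{v_1>0\}$, even in $v_2$. It satisfies
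\begin{equation}\label{G}
G(v)\le e^{-\tau^\circ(v)},\qquad p^{\,|v_1|+|v_2|}\le e^{-\tau^\circ(v)} .
\end{equation}
The \emph{step tension} $\tau$ equals $\tau^\circ$ on $\{|v_2|\le v_1\}$ and is extended by lattice symmetries. It is continuous and positive; its convexity will be proved in the next section. Put $\tau_0=\tau(1,0)$.

Every bridge splits uniquely at its cuts into \emph{irreducible} ones. Let $d=\|\pi\|-n$. In an irreducible bridge all strips but the last have load at least $5/4$. So $n\le4d+1$, and also $|m|\le d$. The only one with $d=0$ is a straight edge. If $d=1$, there are no decorations or overhangs. Each strip then carries an odd number of plaquettes, and so is a cut. Thus $d=1$ only for the two kinks, which have $n=1$, $m=\pm1$ and weight $p^2$. For $d\ge1$, counting gives
\begin{equation}\label{irr}
\sum_{\pi\text{ irreducible},\ \|\pi\|-n=d}\sw(\pi)\,p^{-n}\le(Kq)^d .
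\end{equation}

Consequently $\sum\sw(\pi)\lambda^n<1$, summed over irreducible bridges, for $\lambda=(1-Kq)/p$ and a suitable $K$. The same sum over all bridges then converges, and so
\[
1-Kq\le pe^{\tau_0}\le1 .
\]
Counting monotone paths gives $e^{-\tau(1,1)}\ge4p^2$. Hence
\begin{equation}\label{corner}
\tau(1,1)<2\tau_0 .
\end{equation}

Put $P(\pi)=\sw(\pi)e^{\tau_0n}$. The sum of $P$ over irreducible bridges is at most $1$. Otherwise a finite family would have sum above $1$, and its $k$-fold concatenations would have exponentially large total $P$-weight. But they have only $O(k^2)$ displacements, and $G(n,m)e^{\tau_0n}\le1$ for each of them.

\begin{lem}[No pinning]\label{pin}
Place bridges along a side of $\Lambda$, with north pointing into $\Lambda$, and compute their weights in $\Lambda$. The bridges of length $n$ that start at a given edge and meet no other side have total weight at most $2ne^{-\tau_0n}$.
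\end{lem}

\begin{proof}
Let the side be $x_2=0$. Let $P_y(\pi)$ be the analogue of $P(\pi)$ for an irreducible bridge started at $x_2=y\ge0$; it is zero if the bridge is not allowed. Put $f(y)=2-2^{-y}$ for $y\in\mathbb Z$. The weight $P$ is symmetric under $m\mapsto-m$, and each kink has $P\ge q/4$. So
\[
\sum P(\pi)f(y+m)=f(y)\sum P(\pi)-2^{-y}\sum P(\pi)\big(\cosh(m\log2)-1\big)\le f(y)-\tfrac q8\,2^{-y}.
\]
For $d\le1$ we have $P_y=P$, except for the kink from $0$ to $-1$, where $f$ vanishes. For $d\ge2$ we have $P_y\le P$ and $f(y+m)>0$, unless some atom reaches the side; this needs $d\ge y/4$. The bound \eqref{irr} also holds for the weights in $\Lambda$, and $|f(y+m)|\le2^{d+1}$. Therefore
\[
\sum P_y(\pi)f(y+m)\le f(y)-\tfrac q8\,2^{-y}+\sum_{d\ge\max(2,y/4)}(Kq)^d\le f(y).
\]
Since $1\le f\le2$ on $y\ge0$, iteration shows that the bridges with $k$ irreducible pieces have total tilted weight at most $2$. Sum over $k\le n$.
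\end{proof}

\section{Large deviations of the profile}

For an integer valued $g\in BV(Q)$, extended by zero outside $Q$, put
\[
\cW(g)=\sum_{k\in\mathbb Z}\int_{\partial^*\{g\ge k\}}\tau(\nu)\,ds .
\]
Here $\partial^*$ is the reduced boundary, $\nu$ its normal and $ds$ length. Let $J(g)$ be the closure of the union of these boundaries.

\begin{prop}\label{lower}
Let $g$ be a finite sum of indicators of polygons in the interior of $Q$, with rational slopes and disjoint boundaries. For every $\eta>0$,
\[
\PP\big(\cN(g,\eta),\ \Gamma\text{ low}\big)\ge e^{-N\cW(g)-o(N)} .
\]
\end{prop}

\begin{proof}
Fix $\epsilon>0$. For each side, rotated so that $|v_2|\le v_1$ and the higher level is to the north, choose an integer vector $v$ along it. Choose also a finite set of bridges with displacement $v$ and total weight at least $e^{-(1+\epsilon)\tau(v)}$. Concatenate such bridges along the scaled side, stopping at a large fixed distance from its ends. Join consecutive strings by undecorated paths of bounded length.

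We obtain distinct dressed families, with one large polymer for each polygon and with bounded heights. Their profiles converge to $g$, and their total weight is at least $c\,e^{-(1+\epsilon)N\cW(g)}$. Now use \eqref{dress}.
\end{proof}

\begin{prop}\label{upper}
Let $U_\infty$ be a closed set, possibly empty, at positive distance from $J(g)$. For every $\epsilon>0$ there is $\eta>0$ such that
\[
\hat\PP(\cN(g,\eta))\le e^{-N(\cW(g)-\epsilon)}
\]
for large $N$, uniformly over heated regions $U\subset NU_\infty$.
\end{prop}

\begin{proof}
\textsc{Case 1.} $g=1_E$. Fix a small $\epsilon$. We use De Giorgi's blow-up theorem and Vitali's covering theorem \cite{AFP}. They give finitely many disjoint closed rectangles $R_i$, centred on $N\partial^*E$, with the following properties, valid on $\cN(g,\eta)$ for small $\eta$.
\begin{itemize}
\item After a lattice symmetry and a shift, $R_i=\{|x_1|\le n_i/2,\ |x_2|\le3n_i/2\}$, with $n_i$ proportional to $N$. In $R_i$ the height $\bar h$ differs from the indicator of $\{x_2>\theta_ix_1\}$, where $0\le\theta_i\le1$, on at most $\epsilon^2n_i^2$ squares.
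\item $\sum n_i\tau(1,\theta_i)\ge N(\cW(g)-\epsilon)$, and $\sum n_i\le CN$ with $C$ independent of $\epsilon$.
\item Each $R_i$ is at distance of order $N$ from $U$. It lies in the interior of $\Lambda$, or else is centred on a side, meets no other side and has $\theta_i=0$.
\end{itemize}
By \eqref{tight} and \eqref{heat} it suffices to bound the sum of $\sw(\omega)K^{s^+}$ over the dressed families with $g_N\in\cN(g,\eta)$.

Consider one rectangle $R$, drop the index, and take loads and cuts within $R$. Call a strip \emph{good} if it has at most $\epsilon n$ wrong squares and load less than $5/4$. It then contains a cut, within distance $\epsilon n+1$ of the line $x_2=\theta x_1$, with heights $0$ and $1$ on its two sides. All but $\epsilon n$ strips have load at least $1$, and all but $\epsilon n$ of the strips that are not good have load at least $5/4$.

Take any block of $k$ consecutive strips. The line crosses at least $\theta k-K\epsilon n$ rows at distance at least $\epsilon n$ from both ends of the block. If $\bar h$ is constant on the part of such a row inside the block, that part has at least $\epsilon n-1$ wrong squares. So these rows carry load at least $\theta k-K\epsilon n$ inside the block. They lie in $\{|x_2|\le n/2+1\}$. In particular, the strips and these rows give $R$ a load of at least $(1+\theta)n-K\epsilon n$.

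If the load of $R$ is at least $1.1(1+\theta)n$, put $n'=0$ and extract nothing from $R$.

Suppose the load is smaller. Then at most $(0.8+K\epsilon)n$ strips are not good. Let $n'$ be the distance between the first and the last good strip. No path of loaded edges leads, inside $R$, from a good cut to the top or the bottom of $R$. Such a path would add a load of $n/4-K\epsilon n>0.2n$ in the rows outside $\{|x_2|\le n/2+1\}$.

The boundary of $\{\bar h\ge1\}$ is an even subgraph of $D$, so it joins the first good cut to the last one. Let $D_0$ be the component of $D$ between these cuts that contains them. As in Dobrushin's lemma, the ceilings adjacent to $D_0$ have constant height in each component of its complement. So the plaquettes and the $Y$ over $D_0$, completed by flat ceilings, form a bridge. We add to it those $X$ that meet $D_0$ and no other part of $D$, and extract this bridge.

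Its displacement is $(n',m')$ with $|m'-\theta n'|\le K\epsilon n$. For given end cuts, the total weight of such bridges is at most
\[
2n\exp\{-n'\tau(1,\theta)+C\epsilon n\}.
\]
This follows from \eqref{G} and the convexity of $\tau^\circ$ in the interior, and from Lemma \ref{pin} at a side.

The two end blocks of $R$ contain no good strips. So, whether or not a bridge was extracted, the atoms that remain have load at least
\[
1.1(1+\theta)(n-n')-K\epsilon n
\]
in $R$. Let $s_0$ be the sum of these quantities over all rectangles.

The weight $\sw(\omega)$ is the product of the weights of the bridges and a factor at most $(Kq)^s$, where $s\ge s_0$ is the size of the remainder. Also $s^+\le s$. The end cuts can be chosen in $N^{C'}$ ways. Each component of $D$ in the remainder is attached to one of them or is a whole large polymer. Such a polymer has at most $KN^2\le K^{\log N}$ positions. Pieces of walls are glued to the bridges at the cuts, which fixes their relative heights. Hence there are at most $K^s$ remainders of size $s$, and their total contribution is at most $2(Kq)^{s_0}$.

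Since $(Kq)^{1.1}\le p$, the second inequality in \eqref{G} bounds the whole sum by
\[
N^{C'}\exp\Big\{-\sum_in_i\tau(1,\theta_i)+C\epsilon N\Big\}.
\]
As $\epsilon$ is arbitrary, this settles Case 1.

\smallskip
\textsc{Case 2.} General $g$. For a ferromagnet in a finite box, the four functions theorem \cite{AD} gives
\[
Z(\mathcal A)Z(\mathcal B)\le Z(\mathcal A\wedge\mathcal B)\,Z(\mathcal A\vee\mathcal B).
\]
Here $\mathcal A,\mathcal B$ are arbitrary sets of configurations, boundary spins included, $Z$ is the total weight, and $\wedge,\vee$ are taken pointwise over all pairs.

Let $j\ge0$, and let $\cH$ be an increasing event depending on finitely many spins. Take $\mathcal A=\cS_n(g,1/8)\cap\cH$ with boundary condition $\xi^0$, and $\mathcal B=\cS_n(j,1/8)$ with boundary condition $\xi^j$. The fractions of wrong spins at most add under $\wedge$ and $\vee$. The two partition functions occur on both sides and cancel. Let the height of the box tend to infinity. Since $\hat\PP^j(\mathcal B)\ge1/2$ by Lemma \ref{dict} and \eqref{tight}, we get
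\begin{equation}\label{four}
\hat\PP\big(\cS_n(g,\tfrac18)\cap\cH\big)\le2\,\hat\PP\big(\cS_n(g\wedge j,\tfrac14)\big)\,\hat\PP^j\big(\cS_n(g\vee j,\tfrac14)\cap\cH\big).
\end{equation}
If $\cH$ is decreasing, the same holds with $\cH$ in the first factor on the right instead of the second.

Define
\[
I(g)=-\lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac1N\log\sup_U\hat\PP(\cN(g,\eta))\ge0 .
\]
Use \eqref{four} without $\cH$, and Lemma \ref{dict} with $C$ arbitrarily large. This gives $I(g)\ge I(g\wedge j)+I((g-j)^+)$. Apply this once with $j=0$ and then repeatedly with $j=1$, using $I(-g)=I(g)$. We obtain
\[
I(g)\ge\sum_{k\ge1}\big(I(1_{\{g\ge k\}})+I(1_{\{g\le-k\}})\big),
\]
and the right side is at least $\cW(g)$ by Case 1.
\end{proof}

It follows that $\tau$ is a norm. Suppose $\tau(u+v)>\tau(u)+\tau(v)$ for some integer vectors. In a polygon with a side parallel to $u+v$, replace that side by a fine zigzag with directions $u$ and $v$. Proposition \ref{lower} for the new polygon contradicts Proposition \ref{upper} for the old one.

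\runin{Walls away from the jumps.} Let $s_\epsilon$ be the total size of the atoms of large polymers at distance at least $\epsilon N$ from $NJ(g)$.

\begin{prop}\label{hair}
For all $\epsilon,\epsilon'>0$ there is $\eta>0$ such that, for large $N$,
\[
\PP\big(\cN(g,\eta),\ \mathcal D,\ s_\epsilon\ge\epsilon'N\big)\le e^{-N(\cW(g)+\epsilon'/8)} .
\]
\end{prop}

\begin{proof}
By \eqref{tight} we may assume $\|\bA\|\le CN$. For $1\le i\le\sqrt N$, let $U_i$ be the union of the squares at distance at least $\epsilon N/2+iN^{1/3}$ from $NJ(g)$. On $\mathcal D$, each atom is within $N^{1/4}$ of at most one $\partial U_i$. So $s^\partial\le2C\sqrt N$ for some $i$, while $s^+\ge\epsilon'N$. For this $i$, \eqref{heat} gives
\[
\rho(\bA)\le e^{-\epsilon'N/4+o(N)}\hat\rho_i(\bA).
\]
Hence the probability is at most $e^{-\epsilon'N/4+o(N)}\sum_i2\hat\PP_i(\cN(g,\eta))$. Apply Proposition \ref{upper}.
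\end{proof}

\begin{prop}\label{lines}
Let $g=\sum_{k=1}^\ell1_{S_k}$, where $Q\supseteq S_1\supseteq\dots\supseteq S_\ell$ are convex bodies. Put $S_k=\emptyset$ for $k>\ell$ and $S_k=\mathbb R^2$ for $k\le0$. For every small $\epsilon>0$ there are $\eta,c>0$ such that the following event has $\PP$-probability at most $e^{-N(\cW(g)+c)}$:

$\cN(g,\eta)$ holds, $\Gamma$ is low, and some level line of some layer $k$ has diameter at least $\epsilon N$ and leaves the $\epsilon N$-neighbourhood of $N\partial S_k$.
\end{prop}

\begin{proof}
Such a line has a piece of diameter at least $\epsilon N/4$ at distance at least $3\epsilon N/4$ from $N\partial S_k$. This piece is bordered by a path of $+$ cubes and by a path of $-$ cubes.

If it lies outside $NS_k$, put $j=\min(k-1,\ell)$ and $O=\mathbb R^2\setminus S_{j+1}$, and keep the $+$ path. If it lies inside, put $j=\max(k,0)$ and $O=S_j$, and keep the $-$ path. Let $O_r$ be the set of points at distance more than $r$ from the complement of $O$; it is connected. In both cases we have a long path over $NO_{2\epsilon/3}$ whose spins are opposite to those of $\xi^j$. For given $j$ and sign, the existence of such a path in some layer $|k|\le H$ is a monotone event $\cH$.

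Apply \eqref{four} and Lemma \ref{dict}, and bound the factor without $\cH$ by Proposition \ref{upper}. Note that $\cW(g\wedge j)+\cW((g-j)^+)=\cW(g)$. It remains to gain a factor $e^{-cN}$ from $\cH$ for the profile $g\vee j$ under $\PP^j$, or $g\wedge j$ under $\PP$. This profile equals $j$ on $O$.

Let $\epsilon'$ be much smaller than $\epsilon$. We may impose $\mathcal D$ on a spin event at the cost of a factor $2$ and an additive error $e^{-N^2}$. By Proposition \ref{hair} we may assume $s_{\epsilon/4}<\epsilon'N$. By the Peierls bound given $\Gamma$, and Proposition \ref{upper}, we may assume that no contour enclosing a cube of $B$ has more than $\epsilon'N$ plaquettes. We show that $\cH$ is then impossible.

The walls meeting $NO_{\epsilon/2}$ have diameter at most $\epsilon'N$, and those in large polymers surround a total area at most $(\epsilon'N)^2$. The other walls, by themselves, form an interface that is flat over $NO_{\epsilon/2}$. Its height is $j$, by the $L^1$ constraint.

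If a cube of the path has spin opposite to that of its side of $\Gamma$, it is enclosed by an outermost contour. The path cannot leave this contour, so it is short. Otherwise the whole path lies over the filled projections of the walls meeting $NO_{\epsilon/2}$. These closed sets are nested or disjoint, so the path lies over one of them and is again short.
\end{proof}

\section{Wulff shapes and optimal stacks}

The bulk and surface costs add up to
\[
\cE_\delta(g)=\frac{(\delta-2m^*\int g)^2}{16\varrho\chi}+\cW(g).
\]
Let $W=\{x:x\cdot v\le\tau(v)/\tau_0\text{ for all }v\}\subset Q$. Its area $\alpha$ is less than $4$, by \eqref{corner}. For $0<r\le1$, the \emph{Wulff shape} of radius $r$ is $rW$. The \emph{Wulff plaquette} of radius $r$ is $(1-r)Q+rW$. It is the union of the translates of $rW$ in $Q$, and has area $b(r)=4-(4-\alpha)r^2$.

The minimum of $\cW(1_S)/\tau_0$ over convex $S\subset Q$ of area $b$ is
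\[
F(b)=2\sqrt{\alpha b}\quad(b\le\alpha),\qquad F(b)=8-2\sqrt{(4-\alpha)(4-b)}\quad(b\ge\alpha).
\]
It is attained by a Wulff shape and by a plaquette, respectively \cite{SS}, \cite[Section 3]{IS2}. In both cases $F'=1/r$. The minimizer is unique up to translation. Otherwise, by the Brunn--Minkowski inequality, the Minkowski average of two minimizers would have the same cost and a larger area.

The next statement is essentially in \cite[Section 3]{IS2}, where it is proved for families of curves and $4/(4-\alpha)\notin\mathbb N$. We give a short proof in our setting.

\begin{prop}\label{stacks}
Every minimizer of $\cE_\delta$ is of the form $\sum_{k=1}^\ell1_{S_k}$, $\ell\ge0$. The sets $S_1=\dots=S_{\ell-1}$ are a plaquette of some radius $r$. The set $S_\ell$ is the same plaquette or a translate of $rW$. We call $(S_k)$ an \emph{optimal stack}.

There are $0=\delta_0<\delta_1<\dots\to\infty$ such that for $\delta_\ell<\delta<\delta_{\ell+1}$ the optimal stack has $\ell$ layers and is unique up to translations of $S_\ell$. At $\delta_\ell$, $\ell\ge1$, stacks with $\ell-1$ and $\ell$ layers are both optimal. The second has the larger area and, if $\ell\ge2$, the larger radius.
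\end{prop}

\begin{proof}
Minimizers exist by compactness and lower semicontinuity. Put $u=\delta/2m^*$ and $\Theta=2\varrho\chi\tau_0/(m^*)^2$.

A minimizer has no negative values. Otherwise its integral could be obtained more cheaply by shrinking its positive part, or $g=0$ would be better. Split its level sets into indecomposable components, of areas $b_i$. Their costs add, and each costs at least as much as its convex hull \cite{ACMM}. Centred optimal shapes are nested, so any choice of areas can be realized. Hence the components are optimal shapes, and their areas minimize
\[
\frac{(u-a)^2}{2\Theta}+\sum F(b_i),\qquad a=\sum b_i .
\]
Stationarity gives them a common radius $r\le1$, with $u=a+\Theta/r$. By strict concavity, at most one $b_i$ is less than $\alpha$. A plaquette contains all the other shapes of its radius, so the components lie on different levels. This proves the first statement. Call a stack type 1 if $b_\ell<\alpha$, and type 2 otherwise.

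For type 1, put $c_\ell=\alpha-(\ell-1)(4-\alpha)$. The Hessian in the area of the top layer and the total area of the others is nonnegative only if $2c_\ell r^3\ge\Theta$. In this range $u=4(\ell-1)+c_\ell r^2+\Theta/r$ is strictly increasing in $r$, and is less than $\ell\alpha+\Theta$. Also $a<\ell\alpha$. For type 2, $u=\ell b(r)+\Theta/r$ is strictly decreasing in $r$, and is at least $\ell\alpha+\Theta$. So $u$ and $\ell$ determine the stack up to translations of $S_\ell$.

Suppose that stacks with $\ell<\ell'$ layers are optimal for the same $u$. Then $a<a'$, and so $r<r'$ if $\ell\ge1$. Indeed, $a\ge a'$ would give $r\ge r'$ and $a\le\ell b(r)\le(\ell'-1)b(r')<a'$.

We claim that $\ell'=\ell+1$. Suppose $\ell'\ge\ell+2$, and let $b'$ be the area of the top layer of the second stack. If $a<a'-b'$, moving this layer to the first stack lowers the sum of the two energies, which is impossible. This inequality holds in three cases:
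\begin{itemize}
\item if $\ell=0$;
\item if the first stack has type 1, because $a<\ell\alpha<a'-b'$;
\item if the second has type 1, because $c_{\ell'}>0$ gives $(\ell'-1)\alpha>4(\ell'-2)\ge a$.
\end{itemize}
If both have type 2, we use that $\ell F(a/\ell)$ is jointly convex on $\{\ell\alpha\le a\le4\ell\}$. The convex combination with $\ell+1$ layers then has strictly smaller energy. This proves the claim.

The optimal area is nondecreasing in $u$, since the only term coupling $u$ and $a$ is $-ua/\Theta$. Limits of optimal stacks are optimal and have the same number of layers, since $r\ge\Theta/u$. So the number of layers is locally constant, except at isolated points where it jumps up by one. It is zero for $u<\Theta$. It tends to infinity, because with boundedly many layers the energy grows quadratically in $u$.
\end{proof}

If $\Theta\le\alpha/2$, the critical droplet fits into the box. The bound $\sum F(b_i)\ge2\sqrt{\alpha a}$ then gives $\delta_1=3m^*(4\alpha\Theta^2)^{1/3}$, and the first monolayer is born with area $\delta_1/3m^*$. This is the Ising counterpart of the threshold in \cite{IS1}.

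\section{Main result}

\begin{thm}\label{main}
There is $\beta_0$ such that the following holds for all $\beta\ge\beta_0$, $\varrho>0$, $\delta\ge0$ and $\epsilon>0$. With $\PP_B(\,\cdot\mid M=M_N)$-probability tending to one, there is an optimal stack $S_1\supseteq\dots\supseteq S_\ell$ for $\cE_\delta$ with these properties.
\begin{enumerate}
\item[(a)] Every wall of size greater than $\log N$ projects into the $\epsilon N$-neighbourhood of $N\bigcup_k\partial S_k$. At every point $Nx$ outside this neighbourhood, the heights of these walls add up to $\#\{k:x\in S_k\}$.
\item[(b)] For $1\le k\le\ell$, layer $k$ has a level line within Hausdorff distance $\epsilon N$ of $N\partial S_k$. Every level line of diameter at least $\epsilon N$ belongs to one of these layers and lies within $\epsilon N$ of the corresponding curve.
\end{enumerate}
In particular, for $\delta<\delta_1$ all walls have size at most $\log N$, and for $\delta_\ell<\delta<\delta_{\ell+1}$ there are exactly $\ell$ monolayers. Moreover,
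\[
\lim_{N\to\infty}\frac1N\log\PP_B(M=M_N)=-\min\cE_\delta .
\]
\end{thm}

\section{Proof of the main result}

By Bayes' rule, the conditional probability of $\Gamma$ is proportional to $\PP_B(\Gamma)P_\Gamma$. Call an event negligible if its conditional probability tends to zero. For tame interfaces, Lemma \ref{box} and \eqref{gauss} give
\begin{equation}\label{bayes}
\PP_B(\Gamma)P_\Gamma=\PP(\Gamma)\exp\Big\{-N\frac{(\delta-2m^*\int g_N)^2}{16\varrho\chi}+o(N)\Big\}.
\end{equation}

\smallskip\noindent\textsc{Step 1.} \emph{The denominator.} Approximate an optimal stack by strictly nested convex polygons. Proposition \ref{lower}, Lemma \ref{tame} and \eqref{bayes} give
\[
\PP_B(M=M_N)\ge e^{-N\min\cE_\delta-o(N)} .
\]
Fix $C$ so large that the exceptional events of Lemmas \ref{LLT}, \ref{box} and \ref{tame} are negligible.

\smallskip\noindent\textsc{Step 2.} \emph{The interface is low.} Suppose $\Gamma$ rises above $H/2$; the other case is symmetric. We may assume that $n_f\le CN$, $|\Gamma|\le N^{5/2}/2$ and $|L'_\Gamma(0)-M_N|\le CN^2$. Some layer $k\in(H/4+1,3H/8)$ contains a bounded number of vertical plaquettes of $\Gamma$, and hence a bounded number of cubes of $V(\Gamma)$.

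Remove the layers $k,k+1,\dots$ from $V(\Gamma)$. Let $\Gamma'$ be the unbounded component of the boundary of what remains. Then $\Gamma'\setminus\Gamma$ consists of bottom faces of those cubes of layer $k$, and every component of $\Gamma\setminus\Gamma'$ touches one of these cubes. Put $s=|\Gamma\setminus\Gamma'|\ge H/8$.

Given $\Gamma'$ and $s$, there are at most $N^{C'}K^s$ choices of $\Gamma$. By \eqref{w}, $\PP_B(\Gamma)\le C'(Kq)^s\PP_B(\Gamma')$. So $s>N^{5/4}$ is negligible. For smaller $s$, \eqref{Delta} and isoperimetry give $\Delta(\Gamma,\Gamma')\le Ks^{3/2}=o(sN)$, and this is also $o(N^2)$. Then \eqref{ratio} gives $P_\Gamma\le N^2e^sP_{\Gamma'}$. The conditional probability of these interfaces is thus at most $N^{C'}(Kq)^{H/8}$.

From now on the interface is $C$-tame and $\mathcal D$ holds.

\smallskip\noindent\textsc{Step 3.} \emph{The profile.} The profile lies in a compact set. Remove from it any open neighbourhood of the minimizers, and cover the rest by finitely many small balls. By Proposition \ref{upper} and \eqref{bayes}, each ball is negligible. Covering the whole compact set in the same way gives the upper bound on $\PP_B(M=M_N)$, and with it the last formula of the theorem.

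\smallskip\noindent\textsc{Step 4.} \emph{No intermediate polymers.} Let $A$ be a polymer with $\log N<s=\|A\|\le\epsilon'N$, where $\epsilon'<\varrho/5$. Let $\Gamma'$ be the interface with $A$ removed. It lies in $\{|z|\le3H/4\}$.

Compare \eqref{col} for $\Gamma$ and $\Gamma'$. The height terms differ in total by at most $2\sum|h_A|\le Ks^2$. Take a square of side $K(s+\log^2N)$ centred at $A$. Outside it, the terms $r_y$ differ in total by $o(1)$. Inside it, their absolute sum is at most $K$ times the number of plaquettes over the doubled square, plus $o(1)$. By tameness,
\[
\Delta(\Gamma,\Gamma')\le K(s^2+CN).
\]
If $\epsilon'$ is small enough, \eqref{ratio} gives $P_\Gamma\le C'N^{3/2}e^sP_{\Gamma'}$. With Lemma \ref{box}, the conditional probability of such a polymer is at most
\[
C'N^{3/2}\sum_{A\text{ large}}z(A)e^{\|A\|}\le C'N^{7/2}(Kq)^{\log N}\to0 .
\]

\smallskip\noindent\textsc{Step 5.} \emph{The shapes.} Take also $\epsilon'<\epsilon/10$. Cover the compact set of minimizers by finitely many small balls $\cN(g,\eta)$ centred at minimizers. By Step 3 the profile lies in one of them. By Proposition \ref{hair} and \eqref{bayes} we may assume $s_{\epsilon/4}<\epsilon'N$ there.

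By Step 4, every large polymer has size greater than $\epsilon'N$. If it reached distance $\epsilon N/2$ from $NJ(g)$, it would contribute at least $\epsilon'N$ to $s_{\epsilon/4}$. So all large polymers lie within $\epsilon N/2$ of $NJ(g)$, and hence so do all walls of size greater than $\log N$.

Let $Nx$ be at distance more than $\epsilon N$ from $NJ(g)$. The heights of these walls add up to $\bar h$ at $Nx$. Both $g_N$ and $g$ are constant on the ball of radius $\epsilon/3$ around $x$, and they agree there if $\eta$ is small. This proves (a).

The second statement of (b) follows in the same way from Proposition \ref{lines}. For the first, use what has been proved with a much smaller $\epsilon_1$ in place of $\epsilon$. Deep inside $NS_\ell$, the interface is flat at height $\ell$ outside disjoint closed sets of diameter at most $\log N$. So in each layer $1\le k\le\ell$ the set $V(\Gamma)$ has a component of macroscopic diameter there. Its outer boundary belongs to a level line which surrounds a point deep inside $NS_k$ and lies within $\epsilon_1N$ of $N\partial S_k$. Since $S_k$ is convex, every point of $N\partial S_k$ is within $C'\epsilon_1N$ of this line. This proves (b) and completes the proof. \qed

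\section{Conclusions}

We have shown that the Ising interface with Dobrushin boundary conditions absorbs a magnetization of order $N^2$ by creating macroscopic monolayers, one at a time and without end. Several questions remain open.

Our proof needs low temperature, although the picture should hold in the whole rigid phase. It treats a fixed $\delta$, and not the regime $M_N\gg N^2$, where the number of layers diverges. It does not resolve the structure of the steps within $o(N)$ of the limiting curves, where Ferrari--Spohn fluctuations are expected along the sides \cite{IS2,FS}. Finally, we have not treated periodic boundary conditions or the facets of a free Wulff crystal, both proposed at the end of \cite{IS1}.

\end{document}
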